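\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\Supp}{supp}
\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\TT{\mathbb{T}} \def\RR{\mathbb{R}} \def\NN{\mathbb{N}} \def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}} \def\ep{\varepsilon} \def\p{\partial}
\numberwithin{equation}{section}

\begin{document}

\title[Nonuniqueness with a null singular set]{Vortex relays in the planar Navier--Stokes equations: nonunique solutions with a null singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how small the singular set of a nonunique weak solution of the two-dimensional Navier--Stokes equations can be. From every finite-energy datum on the torus we construct infinitely many global weak solutions whose singular set is compact, has zero one-dimensional parabolic Hausdorff measure, and has projections of Hausdorff dimension zero both in time and in space. In particular, the conclusion of the Caffarelli--Kohn--Nirenberg theorem does not imply uniqueness in the plane. This settles in two dimensions the question of Cheskidov and Luo on space-time partial regularity of wild solutions.
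\end{abstract}

\maketitle

\section{Introduction}

We consider the Navier--Stokes equations on $\TT^2=\RR^2/\ZZ^2$,
\begin{equation}\label{eq:NS}
\begin{cases}
\p_t u-\Delta u+\D(u\otimes u)+\nabla p=0,\quad \D u=0,\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
for velocity fields of zero mean. A weakly divergence-free field $u\in L^2([0,T]\times\TT^2)$ is a \emph{weak solution} if
\begin{equation}\label{eq:weak}
\int_{\TT^2}u_0\cdot\varphi(0)\,dx+\int_0^T\!\!\int_{\TT^2}u\cdot(\p_t\varphi+\Delta\varphi+u\cdot\nabla\varphi)\,dx\,dt=0
\end{equation}
for all divergence-free $\varphi\in C_c^\infty([0,T)\times\TT^2)$. Its \emph{singular set} consists of the points $(t,x)$, $t>0$, near which $u$ is not essentially bounded. A set $E$ is null for the one-dimensional parabolic Hausdorff measure, written $\mathcal P^1(E)=0$, if it can be covered by cylinders $(t_i-r_i^2,t_i+r_i^2)\times B_{r_i}(x_i)$ with $\sum r_i$ arbitrarily small. The benchmark for the size of singular sets is the following theorem.

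\begin{theorem}[Caffarelli--Kohn--Nirenberg \cite{CKN}]\label{thm:CKN}
The singular set $\mathcal S$ of a suitable weak solution of the three-dimensional Navier--Stokes equations satisfies $\mathcal P^1(\mathcal S)=0$.
\end{theorem}

Weak solutions that do not obey an energy inequality are not unique, even from smooth data \cite{BV,CL1}. Such wild solutions can have few singular times, but the known constructions do not keep the singular set small in space. Cheskidov and Luo \cite{CL1} point this out and raise the question whether wild solutions can be partially regular in space-time. We answer it in the plane.

\begin{theorem}\label{thm:short}
For every divergence-free $u_0\in L^2(\TT^2)$ of zero mean, \eqref{eq:NS} has infinitely many global weak solutions whose singular set $\mathcal S$ is compact and satisfies
\[
\mathcal P^1(\mathcal S)=0,\qquad \dim_H\pi_t(\mathcal S)=\dim_H\pi_x(\mathcal S)=0,
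\]
where $\pi_t$ and $\pi_x$ are the projections onto the time axis and onto $\TT^2$.
\end{theorem}

Two comments put these bounds in context.
\begin{enumerate}
\item The first bound is the conclusion of Theorem \ref{thm:CKN}, although at most one of the solutions is a Leray solution.
\item The other two are optimal in terms of dimension. Indeed, a solution with smooth data that is bounded on $[0,T]\times\TT^2$ is the classical one, so some singular points are needed.
\end{enumerate}

\subsection{Background and comparison}
In two dimensions Leray solutions are unique and smooth for $t>0$. Convex integration, introduced in fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DS}, produces other weak solutions, as Buckmaster and Vicol \cite{BV} first showed in three dimensions. The following is known about the singular sets of nonunique solutions with smooth data.
\begin{enumerate}
\item \cite{BCV} (Buckmaster, Colombo, and Vicol): for $d=3$, solutions in $C_tL^2$ whose singular times have dimension less than $1$.
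\item \cite{CL1} (Cheskidov and Luo): for $d\ge2$, solutions in $L^p_tL^\infty$, $p<2$, whose singular times have arbitrarily small dimension. At a singular time the whole torus is singular.
\item \cite{CDP} (Cheskidov, Dai, and Palasek): for $d\ge2$, solutions with one singular time. The theorem there does not bound the singular set within that time slice.
\end{enumerate}
Already for $d=2$, a single time slice has parabolic dimension $2$. In three dimensions there are also nonunique suitable solutions, with a singular force \cite{ABC} or with singular data \cite{HQSZ}. Weak-strong uniqueness excludes such examples as long as a classical solution exists.

We deduce Theorem \ref{thm:short} from an approximation theorem.

\begin{theorem}\label{thm:main}
Let $T,\ep>0$ and let $v\in C^\infty([0,T]\times\TT^2)$ be divergence-free with zero spatial mean. Then there are a weak solution $u$ of \eqref{eq:NS} with $u_0=v(0)$ and a compact set $\mathcal S\subset(0,T)\times\TT^2$ with the following properties.
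\begin{enumerate}
\item $u$ and all its spatial derivatives are continuous on $([0,T]\times\TT^2)\setminus\mathcal S$.
\item $\mathcal P^1(\mathcal S)=0$.
\item $\pi_t(\mathcal S)$ and $\pi_x(\mathcal S)$ have Hausdorff dimension zero.
\item $\|u-v\|_{L^1_tL^2}+\|u(T)-v(T)\|_{L^\infty}\le\ep$.
\end{enumerate}
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item By (1) and the equation, $u$ is a classical solution at all times outside $\pi_t(\mathcal S)$.
\item To obtain Theorem \ref{thm:short}, follow the Leray solution up to $t=1$. On $[1,2]$ apply Theorem \ref{thm:main} with $\ep=1/4$ and $v(2)=k(\sin2\pi x_2,0)$, $k\in\NN$. Continue classically after $t=2$. Different $k$ give different solutions.
\item We prove no bound on $\sup_t\|u(t)\|_{L^2}$, and we do not treat three dimensions. We do not know whether the parabolic dimension of $\mathcal S$ can be made strictly less than $1$.
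\end{enumerate}
\end{remark}

\subsection{Strategy of the proof}
Each step of the iteration makes the Reynolds stress smaller and confines it to a smaller set. Scaling explains the difficulty. Momentum $I$ placed in a disc of radius $r$ has Reynolds number $I/r$. So if the forcing is to stay perturbative, the radii must add up to at least the total momentum delivered. Circulation has no such cost, since a weak point vortex is perturbative at all scales. But a stress supported in a disc cannot put net circulation into it. The circulation has to be carried there by the fluid.

We carry it with a small, fast vortex dipole that has a slight excess of one sign and therefore moves along a circle. It evolves by the unforced equations for $n$ times its own size. Then it is reset by an impulse that preserves its circulation and its first and second moments. The resets cover a fraction of order $1/n$ of the path, and $n$ is arbitrary. We call this a relay. Its duration tends to zero with the size of the dipole, so the surrounding flow is frozen.

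Several ingredients come from earlier work. Perturbations concentrated on such short times that they are negligible in $L^1_t$, while their squares are not, are the temporal intermittency of Cheskidov and Luo \cite{CL1,CL2}. Lamb--Chaplygin dipoles were used as building blocks by Bru\`e, Colombo, and Kumar \cite{BCK}; see \cite{NW} for Hill vortices. Impulsive forces appear in Shnirelman's construction \cite{Sh}. Confining errors by means of exact solutions goes back to Isett \cite{Is} and to \cite{BCV}.

\subsection*{Organization}
\begin{itemize}
\item Section \ref{sec:main} states the iteration step and derives Theorem \ref{thm:main} from it.
\item Section \ref{sec:stab} proves stability and concentrates the stress in space.
\item Section \ref{sec:ovals} replaces the stress by impulses on circular arcs.
\item Section \ref{sec:relay} realizes each arc by a relay.
\item Section \ref{sec:end} completes the iteration step.
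\item Appendix \ref{sec:app} contains kernel bounds and a local antidivergence.
\end{itemize}

\section{The main proposition and proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Notations}
We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\p_2,\p_1)$, and $\PP$ for the Leray projection. The planar Biot--Savart kernel is $K(x)=x^\perp/(2\pi|x|^2)$. The periodic one is $K_\TT$; it annihilates constants. The kernel of $e^{t\Delta}\PP\D$ is $\mathcal O_t$. Functions on $\RR^2$ are regarded as functions on $\TT^2$ by periodization.

The letter $M$ denotes universal constants. Constants in $\lesssim$ and $O(\cdot)$ may depend on quantities already fixed, but not on the parameter being sent to its limit.

Fix a radial $\zeta\in C_c^\infty(B_1)$ with $\int\zeta=1$ and $\int|x|^2\zeta=0$, and put $\zeta_h=h^{-2}\zeta(\cdot/h)$. The \emph{moments} of a vorticity $\omega$ on $\RR^2$ are $\int\omega$, $\int x\,\omega$ and $\int|x|^2\omega$. Convolution with $\zeta_h$ preserves them.

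\subsection{Navier--Stokes--Reynolds system}
Fix the datum $v(0)$. A \emph{stress} is a finite sum $R=R^0+\sum_jR^j\delta_{t_j}$, where $0<t_j<T$ and $R^0(t,x)$, $R^j(x)$ are smooth symmetric matrix fields. The terms $R^j\delta_{t_j}$ are \emph{impulses}. The \emph{mass} of $R$ is $\|R\|=\|R^0\|_{L^1_{t,x}}+\sum_j\|R^j\|_{L^1}$. By two-dimensional global regularity, the system
\begin{equation}\label{eq:NSR}
\p_tu-\Delta u+\PP\D(u\otimes u)=\PP\D R,\qquad \D u=0,\qquad u(0)=v(0)
\end{equation}
has a unique piecewise smooth, right-continuous solution $u[R]$. It jumps by $\PP\D R^j$ at $t_j$.

\begin{proposition}\label{prop:main}
Let $\Omega\subset(0,T)\times\TT^2$ be open, let $R$ be a smooth stress with compact support in $\Omega$, and let $0<\delta<1$. There is a smooth stress $R_1$ with compact support in $\Omega$ such that the following hold.
\begin{enumerate}
\item $\|R_1\|\le\delta$.
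\item The set $\Supp R_1$ is covered by finitely many parabolic cylinders whose radii satisfy $\sum r_i\le\delta$. Its two projections are covered by finitely many open intervals and open discs, respectively, whose radii satisfy $\sum r_i^\delta\le\delta$.
\item The difference $w=u[R_1]-u[R]$ satisfies
\[
\|w\|_{L^2_{t,x}}\le M\|R\|^{1/2}+\delta,\qquad \|w\|_{L^1_tL^2}\le\delta,\qquad |w|\le\delta\ \text{ outside }\Omega.
\]
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}
Let $W=\Delta^{-1}(\p_tv-\Delta v+\PP\D(v\otimes v))$. Then $v=u[\nabla W+\nabla W^T]$. Cut this stress off near $t=0$ and $t=T$. By Lemma \ref{lem:stab} with $p=\infty$, we obtain $R_1$ with compact support in $\Omega_1=(0,T)\times\TT^2$ such that $u_1=u[R_1]$ satisfies (4) with $\ep/2$.

Given $R_n$ and $\Omega_n$, apply Proposition \ref{prop:main} with $\delta_n=2^{-n-2}\min(\ep,1)$ to get $R_{n+1}$, and put $u_{n+1}=u[R_{n+1}]$. Let $\Omega_{n+1}$ be an open neighborhood of $\Supp R_{n+1}$ whose closure lies in $\Omega_n$ and is still covered as in part (2) of the proposition.

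Since $\sum\|R_n\|^{1/2}<\infty$, the fields $u_n$ converge in $L^2_{t,x}$ to some $u$. Since $\|R_n\|\to0$, the limit satisfies \eqref{eq:weak}, and for a.e. $t$
\begin{equation}\label{eq:mild}
u(t)=e^{t\Delta}v(0)-\int_0^t\mathcal O_{t-s}*(u\otimes u)(s)\,ds.
\end{equation}
The coverings give (2) and (3) for $\mathcal S=\bigcap_{n\ge2}\overline{\Omega_n}$. A point outside $\mathcal S$ has a neighborhood that misses $\Omega_n$ for all large $n$. There $u_n$ converges uniformly, so $u$ is continuous off $\mathcal S$. Summing the $\delta_n$ gives (4).

It remains to treat the derivatives in (1). Let $\chi$ be a cutoff supported away from $\mathcal S$ and equal to $1$ near a given point. By \eqref{eq:oseen}, the contribution of $(1-\chi)u\otimes u\in L^1_{t,x}$ to \eqref{eq:mild} has bounded spatial derivatives of all orders near that point. By \eqref{eq:holder}, if $\chi u\otimes u\in L^\infty_tC^\alpha$, then its contribution is in $L^\infty_tC^{\alpha+1/2}$. Starting from $\alpha=0$, we find that all spatial derivatives are locally bounded off $\mathcal S$. They are continuous by interpolation. \qed

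\section{Stability and concentration in space}\label{sec:stab}

\subsection{Stability}
The \emph{Stokes response} of a stress $R$ is $Z[R](t)=\int_{[0,t]}\mathcal O_{t-s}*R(ds)$.

\begin{lemma}\label{lem:stab}
Let $2<p\le\infty$, $u=u[R]$, $u'=u[R']$ and $0\le t_0<T$. Let $z$ solve the Stokes system on $[t_0,T]$ with stress $R'-R$ and with $z(t_0)=(u'-u)(t_0)$. There are $c,C>0$, depending only on $p$, $T$ and $\|u\|_{L^\infty_{t,x}}$, such that on $[t_0,T]$
\[
\sup_t\|z\|_{L^p}\le c\quad\Longrightarrow\quad\sup_t\|u'-u\|_{L^p}\le C\sup_t\|z\|_{L^p}.
\]
\end{lemma}
\begin{proof}
The difference $d=u'-u$ satisfies
\begin{equation}\label{eq:d}
d(t)=z(t)-\int_{t_0}^t\mathcal O_{t-s}*(u\otimes d+d\otimes u+d\otimes d)\,ds.
\end{equation}
By \eqref{eq:LpLq}, $\|(d-z)(t)\|_{L^p}\lesssim\int_{t_0}^t(t-s)^{-\frac12-\frac1p}(\|d\|_{L^p}+\|d\|_{L^p}^2)\,ds$. The kernel is integrable and $d-z$ is continuous in time. The claim follows from the singular Gr\"onwall inequality and a continuity argument.
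\end{proof}

\begin{lemma}\label{lem:approx}
Let $R$ and $R_k$ be stresses of bounded mass supported in a compact set $\mathcal K$. Suppose $Z[R_k-R]\to0$ in $L^\infty_tL^p$ for some $p>2$. Then $u[R_k]\to u[R]$ in $L^\infty_tL^p$, and uniformly on compact subsets of $G=([0,T]\times\TT^2)\setminus\mathcal K$.
\end{lemma}
\begin{proof}
The first claim is Lemma \ref{lem:stab}. By \eqref{eq:oseen}, the fields $z_k=Z[R_k-R]$ have spatial gradients bounded locally in $G$, uniformly in $k$. Hence $z_k\to0$ locally uniformly in $G$.

Suppose $d_k=u[R_k]-u[R]\to0$ in $L^\infty_tL^q$ locally in $G$, for some $q>2$. Split the quadratic terms in \eqref{eq:d} with a cutoff supported in $G$ and equal to $1$ near a given point. The outer part tends to $0$ in $L^1_{t,x}$, so its contribution tends to $0$ uniformly near that point. By \eqref{eq:LpLq}, the contribution of the inner part tends to $0$ in $L^\infty_tL^{q_1}$ whenever $q_1\ge q$ and $\frac12-\frac1{q_1}<2(\frac12-\frac1q)$. Starting from $q=p$, we reach $q=\infty$ in finitely many steps.
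\end{proof}

We say that $R'$ is \emph{$\delta$-close to $R$ relative to $\Omega$} if $\sup_t\|u[R']-u[R]\|_{L^2}\le\delta$ and $|u[R']-u[R]|\le\delta$ outside $\Omega$. To apply Lemma \ref{lem:approx} we use that, for a finite matrix-valued measure $S$,
\begin{equation}\label{eq:short}
\|\mathcal O_t*S\|_{L^p}\lesssim t^{-1/2}\big\|e^{t\Delta/2}|S|\big\|_{L^p}.
\end{equation}

\subsection{Concentration in space}
\begin{lemma}\label{lem:space}
Let $R$ be smooth with compact support in $\Omega$, and let $\delta,\delta'\in(0,1)$. There is a smooth $R'$ with $\Supp R'\subset\Supp R$ and $\|R'\|\le\|R\|+\delta'$ that is $\delta'$-close to $R$ relative to $\Omega$, and such that $\pi_x(\Supp R')$ is covered by finitely many open discs with $\sum r_i^\delta\le\delta$.
\end{lemma}
\begin{proof}
Fix $b>2/\delta$ and $0\le\rho\in C_c^\infty(B_1)$ with $\int\rho=1$. For $\sigma\in\NN$ let $r=\sigma^{-b}$ and
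\[
\Theta(x)=(\sigma r)^{-2}\sum_{k\in\ZZ^2}\rho\big((x-k/\sigma)/r\big),\qquad R'=R\,\Theta.
\]
The support of $\Theta$ lies in $\sigma^2$ discs of radius $r$, and $\sigma^2r^\delta\to0$ as $\sigma\to\infty$. Also $\Theta\rightharpoonup1$, so $\|R'\|\to\|R\|$.

Define $p>2$ by $\frac1{p'}=\frac12+\frac1{4b}$. Interpolation between $L^1$ and $L^\infty$ gives $\|e^{t\Delta}\Theta\|_{L^p}\lesssim1+(\sigma^2(t+r^2))^{-1/p'}$. By \eqref{eq:short}, the times $s$ with $t-s\le\theta$ contribute at most
\[
C\big(\theta^{1/2}+\sigma^{-2/p'}r^{1-2/p'}\big)\le C\big(\theta^{1/2}+\sigma^{-1/2}\big)
\]
to $\|Z[R'-R](t)\|_{L^p}$. For fixed $\theta$, the other times contribute $o(1)$ by weak convergence, uniformly in $t$. Now apply Lemma \ref{lem:approx}.
\end{proof}

\section{Arcs and ovals}\label{sec:ovals}

\subsection{The stress of an arc}
Let $m=(\gamma,c,\varrho)$ with $\gamma,\varrho>0$ and $c\in\RR^2$. We call $\p B_\varrho(c)$ the circle of $m$, and we set $I=\gamma\varrho$. For $X$ on this circle define the distribution
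\[
\langle\mu[m,X],\varphi\rangle=\gamma\varphi(X)+\gamma(c-X)\cdot\nabla\varphi(X).
\]
Its moments do not depend on $X$. They are determined by
\begin{equation}\label{eq:moments}
\int\mu=\gamma,\qquad\int x\,\mu=\gamma c,\qquad\int|x-c|^2\mu=-\gamma\varrho^2.
\end{equation}
Conversely, any moments close to these determine a unique nearby triple $m'$, which depends smoothly on them.

Let $\Gamma$ be a quarter of the circle of $m$, running counterclockwise from $A$ to $B$. Let $\tau$ be its unit tangent and $\ell=\pi\varrho/2$ its length. The \emph{arc stress} is the measure $S=-I\,\tau\otimes\tau\,\mathcal H^1|_\Gamma$. It has mass $I\ell$. Along $\Gamma$ we have $\tau'=\tau^\perp/\varrho$ and $\tau^\perp=(c-x)/\varrho$. Therefore
\[
\langle\curl\D S,\varphi\rangle=-I\int_\Gamma\tau\cdot\p_s\nabla^\perp\varphi\,ds=\big[I\tau^\perp\cdot\nabla\varphi+\gamma\varphi\big]_A^B,
\]
that is,
\begin{equation}\label{eq:arc}
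\curl\D S=\mu[m,B]-\mu[m,A].
\end{equation}

\subsection{Approximation by ovals}
For a unit vector $\xi$, let $O_\xi$ be the closed convex $C^1$ curve, centered at $0$, made of four quarter circles of radii $2,1,2,1$, the larger ones being parallel to $\xi$ at their midpoints. A direct integration gives
\begin{equation}\label{eq:oval}
\int_{O_\xi}\tau\otimes\tau\,ds=2\,\xi\otimes\xi+\Big(\frac{3\pi}2-1\Big)\Id.
\end{equation}
Give the four arcs the same $I$. The gradient terms in \eqref{eq:arc} then cancel at the junctions. So $\curl\D$ of the stress of an oval is a sum of four point masses.

\begin{lemma}\label{lem:ovals}
Let $R$ be smooth and supported in the interior of a compact set $\mathcal K\subset\Omega$, and let $\delta'>0$. There is $\sigma\ge20$ such that for all large $\nu\in\NN$ there is a stress
\[
R^\nu=\sum_j(S_j*\zeta_h)\,\delta_{j/\nu},\qquad h=\nu^{-3/2},
\]
with the following properties.
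\begin{enumerate}
\item Each $S_j$ is a sum of at most $16\sigma^2$ arc stresses with $\varrho\in\{1/\sigma,2/\sigma\}$ and $\gamma\lesssim1/\nu$.
\item Summed over all arcs, $\sum I\ell\le M\|R\|+\delta'$.
\item The arcs, placed at their times $j/\nu$, lie in a compact subset of the interior of $\mathcal K$ that does not depend on $\nu$.
\item $R^\nu$ is $\delta'$-close to $R$ relative to $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ range over $e_1,e_2,(e_1\pm e_2)/\sqrt2$. Then $\sum\xi\otimes\xi=2\Id$, and $R=\sum c_\xi\,\xi\otimes\xi$ with $c_\xi$ linear in $R$ and $|c_\xi|\le|R|$. Take a cutoff $0\le\chi\le1$ supported in the interior of $\mathcal K$ and equal to $1$ on $\Supp R$. For small $\eta>0$ put
\[
a_\xi=\chi\,\big(2\sqrt{|R|^2+\eta^2}-c_\xi\big).
\]
These functions are smooth and nonnegative, and $\sum\|a_\xi\|_{L^1_{t,x}}\le12(\|R\|+\eta T)$. Moreover $R=-\sum a_\xi\,\xi\otimes\xi$ up to a scalar multiple of $\Id$, which $\PP\D$ annihilates.

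\emph{Step 1: ovals.} Let $x_k$ run over $\sigma^{-1}\ZZ^2/\ZZ^2$ and define
\[
S^\sigma(t)=-\sum_{\xi,k}\frac{a_\xi(t,x_k)}{2\sigma}\,\tau\otimes\tau\,\mathcal H^1|_{x_k+\sigma^{-1}O_\xi}.
\]
By \eqref{eq:oval}, $\PP\D S^\sigma(t)\to\PP\D R(t)$ in distributions as $\sigma\to\infty$, uniformly in $t$. The measure $|S^\sigma(t)|$ gives mass $\lesssim s^2+s/\sigma$ to each disc of radius $s$. So its heat extension at time $t'$ is $O(1)$ in $L^1$ and $O(t'^{-1/2})$ in $L^\infty$. By \eqref{eq:short}, $\|\mathcal O_{t'}*S^\sigma(t)\|_{L^4}\lesssim t'^{-7/8}$, uniformly in $\sigma$. This is integrable, so $Z[S^\sigma]\to Z[R]$ in $L^\infty_tL^4$.

\emph{Step 2: impulses.} Fix $\sigma$ and let $S_j=\nu^{-1}S^\sigma(j/\nu)$. The field $\PP\D S^\sigma(t)$ is the velocity of a bounded number of point vortices of bounded strength. Hence
\[
\|\mathcal O_{t'}*S_j*\zeta_h\|_{L^4}\lesssim\nu^{-1}(t'+h^2)^{-1/4}.
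\]
The impulses with $0\le t-j/\nu\le\theta$ thus contribute $\lesssim\nu^{-1/4}+\theta^{3/4}$ to $\|Z[R^\nu](t)\|_{L^4}$. The earlier impulses form a Riemann sum for the corresponding part of $Z[S^\sigma](t)$, which converges uniformly in $t$. So $Z[R^\nu]\to Z[S^\sigma]$ in $L^\infty_tL^4$ as $\nu\to\infty$.

Choose $\eta$ small, then $\sigma$ large, and then $\nu$ large. Properties (1) and (3) hold by construction, and (2) follows from the convergence of Riemann sums. The masses of the $R^\nu$ are bounded by (2), so Lemma \ref{lem:approx} gives (4).
\end{proof}

\section{The vortex relay}\label{sec:relay}

Fix an arc stress $S$ with data $m=(\gamma,c,\varrho)$, $A$, $B$, where $\varrho\le1/10$. Fix also $0<h\le\varrho$, $\Lambda>0$ and $n\in\NN$. In this section the small parameter is $r=2^{-k}h\to0$.

\begin{proposition}\label{prop:relay}
Let $U$ be smooth, divergence-free and of zero mean, with $\|\curl U\|_{L^\infty}\le\Lambda$. For small $r$ there are $T_r>0$ and finitely many impulses at times in $[0,T_r]$ such that the solution $u$ with these impulses and $u(0-)=U$ has the following properties, uniformly in $U$.
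\begin{enumerate}
\item The impulses are supported in discs lying within distance $4h$ of the arc. The radii add up to at most $M(h+\ell/n)$, and the total mass is at most $MI(h+\ell/n)$.
\item $T_r\le M\ell r^2/I$, and $\|u(t)\|_{L^2}\le MI/r$ on $[0,T_r]$.
\item $\|\curl u(T_r)\|_{L^\infty}=O(1)$, and $\|u(T_r)-U-\PP\D(S*\zeta_h)\|_{L^\infty}=o(1)$.
\item If $x$ is at distance at least $\eta\ge8h$ from the arc, then $|u(t,x)-U(x)|\le C_\eta\gamma+o(1)$ on $[0,T_r]$, where $C_\eta$ depends only on $\eta$.
\end{enumerate}
\end{proposition}

\subsection{Carriers}
Let $j_1$ be the first positive zero of the Bessel function $J_1$. The Lamb--Chaplygin dipole (see \cite{MH}) is
\[
\omega_L(y)=c_L\,J_1(j_1|y|)\,\frac{y_2}{|y|}\,\mathbf 1_{\{|y|\le1\}},\qquad\text{normalized by }\int y\,\omega_L\,dy=e_2.
\]
We use the following classical facts. The function $\omega_L$ and the velocity $u_L=K*\omega_L$ are Lipschitz. There is $V>0$ such that $\omega_L(y-Vse_1)$ solves the Euler equations. The field $u_L-Ve_1$ is tangent to the unit circle.

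Let $m'=(\gamma',c',\varrho')$ and $I'=\gamma'\varrho'$, and let $X$ lie on the circle of $m'$. Let $Q$ be the rotation with $Qe_2=(c'-X)/\varrho'$, so that $\tau=Qe_1$ is the counterclockwise tangent at $X$. The \emph{carrier} is
\begin{equation}\label{eq:carrier}
\mathcal D[m',X](x)=\frac{I'}{r^3}\,(\omega_L*\zeta_r)\Big(\frac{Q^{-1}(x-X)}r\Big)+\gamma'\zeta_r(x-X).
\end{equation}
It is smooth and supported in $B_{2r}(X)$. Since $\omega_L*\zeta_r$ is odd, the carrier has the same moments as $\mu[m',X]$. For $r\le\varrho'$ we have $\|\mathcal D\|_{L^\infty}\le MI'r^{-3}$ and $\|\mathcal D\|_{L^1}\le MI'r^{-1}$.

\subsection{One hop}
Suppose that at time $0$ the vorticity is $\omega^b+\mathcal D[m',X]$, where $\|\omega^b\|_{L^\infty}=O(1)$ and $m'$ lies in a fixed small neighborhood of $m$. Let the flow $u$ evolve without force up to the time
\[
t_*=\frac{nr^3}{VI'}.
\]
Let $\omega^b(t)$ on $\TT^2$ and $\omega^c(t)$ on $\RR^2$ be the solutions of $\p_t\omega+u\cdot\nabla\omega=\Delta\omega$ with data $\omega^b$ and $\mathcal D[m',X]$. The vorticity of $u$ is $\omega^b(t)$ plus the periodization of $\omega^c(t)$. The $L^1$ and $L^\infty$ norms of $\omega^b$, of $\omega^c$ and of its periodization do not increase.

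\begin{lemma}\label{lem:hop}
For small $r$ the following hold, uniformly in the data above.
\begin{enumerate}
\item On $[0,t_*]$ we have $\int|x-X|^k|\omega^c|\,dx=O(r^{k-1})$ for $k=0,1,2$, and the moments of $\omega^c$ change by $O(r^2)$.
\item $|\omega^c(t_*,x)|\le r^{10}e^{-|x-X|}$ whenever $|x-X-nr\tau|\ge2r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale by $x=X+rQy$, $t=r^3s/I'$, $\omega^c=I'r^{-3}\tilde\omega$ and $u=I'r^{-2}Q\tilde u$. With $\kappa=r/I'$ and $s_*=n/V$,
\[
\p_s\tilde\omega+\tilde u\cdot\nabla\tilde\omega=\kappa\Delta\tilde\omega\quad\text{on }[0,s_*],\qquad\tilde\omega(0)=\omega_L*\zeta_r+(r/\varrho')\zeta.
\]
The datum is supported in $\{|y|\le1+r\}$, is bounded by a universal $A_0$, and converges uniformly to $\omega_L$. Put $\lambda=r^{-1/2}$, so that $\kappa\lambda\to0$.

\emph{Step 1: a rough bound.} The inequality $\|K_\TT*\omega\|_{L^\infty}\le M\|\omega\|_{L^1}^{1/2}\|\omega\|_{L^\infty}^{1/2}$ shows that $|\tilde u|\le U_0$ for a constant $U_0$. For each unit vector $e$, the function $A_0\exp\big(\lambda(2+(U_0+1)s-e\cdot y)\big)$ is a supersolution once $\kappa\lambda\le1$. Hence
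\begin{equation}\label{eq:rough}
|\tilde\omega(s,y)|\le A_0\min\big(1,e^{-\lambda(|y|-R_0)}\big),\qquad R_0=2+(U_0+1)s_*.
\end{equation}
This gives the first claim in (1).

\emph{Step 2: the moments.} Let $u^e=u-K*\omega^c$ on $\RR^2$. It is $O(r^{-2})$ everywhere. We claim that
\begin{equation}\label{eq:ext}
|u^e|=O(1)\quad\text{on }B_{1/4}(X).
\end{equation}
The contribution of $\omega^b$ is bounded. By \eqref{eq:rough}, the part of $\omega^c$ outside $B_{1/4}(X)$ is smaller than any power of $r$. Finally $K_\TT-K$ is smooth on $\overline{B_{1/2}}$, so the remaining part contributes $\lesssim|\int\omega^c|+\int|x-X||\omega^c|+1=O(1)$. This proves \eqref{eq:ext}.

The kernel $K$ is odd and $x\cdot K(x)=0$, so self-interaction does not change the moments. Thus $\int\omega^c=\gamma'$ and
\[
\frac d{dt}\int x\,\omega^c=\int u^e\omega^c,\qquad\frac d{dt}\int|x|^2\omega^c=2\int x\cdot u^e\,\omega^c+4\gamma'.
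\]
Both right-hand sides are $O(r^{-1})$, and $t_*=O(r^3)$. This completes (1).

\emph{Step 3: the limit.} We claim that $\tilde u(s,y)\to u_L(y-Vse_1)$ locally uniformly as $r\to0$. Take any sequence of data with $r\to0$. By \eqref{eq:ext}, $\tilde u=K*\tilde\omega+O(r^2)$ for $|y|\le1/(4r)$. By \eqref{eq:rough} and the equation, a subsequence of $\tilde\omega$ converges weakly-$*$ in $L^\infty$, uniformly in $s$, and $K*\tilde\omega$ converges locally uniformly. The limit is a bounded, compactly supported solution of the Euler vorticity equation with datum $\omega_L$. By Yudovich's uniqueness theorem \cite{Yu} it is $\omega_L(y-Vse_1)$. The sequence was arbitrary, so the convergence is uniform in the data.

\emph{Step 4: a barrier.} Let $\phi$ be a radial $C^2$ function, nondecreasing in $|y|$, with $\phi=(|y|-1)_+^3$ for $|y|\le3/2$ and $\phi=1$ for $|y|\ge2$. The field $u_L-Ve_1$ is Lipschitz and tangent to the unit circle. Therefore $|(u_L-Ve_1)\cdot\nabla\phi|\le L\phi$ for some $L$. Put $\beta=e^{-Ls_*}/(2+2s_*)$ and
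\[
H(s,y)=A_0\exp\Big(-\lambda\big(e^{-Ls}\phi(y-Vse_1)-\beta(1+s)\big)\Big).
\]
Then
\[
(\p_s+\tilde u\cdot\nabla-\kappa\Delta)H\ge\lambda H\Big(\beta-M\sup_{|y-Vse_1|\le2}|\tilde u(s,y)-u_L(y-Vse_1)|-M\kappa\lambda\Big).
\]
By Step 3 this is nonnegative for small $r$. Also $H(0)\ge A_0$ on the support of $\tilde\omega(0)$. The maximum principle gives $|\tilde\omega|\le H$. Hence $|\tilde\omega(s_*,y)|\le A_0\exp(-\lambda e^{-Ls_*}/2)$ for $|y-ne_1|\ge2$. Together with \eqref{eq:rough}, this proves (2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:relay}}
Every impulse below is a change of vorticity with zero moments. Lemma \ref{lem:anti} writes it as $\curl\D R^j$, and the velocity then jumps by $\PP\D R^j$.

\subsubsection*{Launch}
At time $0$ add $\mathcal D[m,A]-\mu[m,A]*\zeta_h$ to the vorticity. This equals
\[
\big(\mathcal D[m,A]-\mu[m,A]*\zeta_r\big)+\sum_{s\in\{r,2r,\dots,h/2\}}\mu[m,A]*(\zeta_s-\zeta_{2s}).
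\]
The term at scale $s$ has zero moments, is supported in $B_{2s}(A)$, and is bounded by $MIs^{-3}$. By Lemma \ref{lem:anti}, the launch is an impulse supported in $B_{2h}(A)$ with mass at most $M\sum_sIs\le MIh$. The vorticity is now $\omega^b_0+\mathcal D[m_0,X_0]$, where
\[
\omega^b_0=\curl U-\mu[m,A]*\zeta_h,\qquad m_0=m,\qquad X_0=A.
\]

\subsubsection*{Resets}
Let $J=\lfloor\ell/(nr)\rfloor$. Suppose $j<J$ and the vorticity is $\omega_j^b+\mathcal D[m_j,X_j]$. Perform one hop, and let $Y=X_j+nr\tau_j$, where $\tau_j$ is the tangent at $X_j$. Take a cutoff $0\le\chi\le1$ supported in $B_{3r}(Y)$ and equal to $1$ on $B_{2r}(Y)$.

Define $m_{j+1}$ from the moments of $\chi\omega^c(t_*)$ through \eqref{eq:moments}. By Lemma \ref{lem:hop}, $|m_{j+1}-m_j|=O(r^2)$. Let $X_{j+1}$ be the point of the circle of $m_{j+1}$ nearest to $Y$. Since $\tau_j$ is tangent to the circle of $m_j$, we have $|X_{j+1}-Y|=O(r^2)$. Now add
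\[
\mathcal D[m_{j+1},X_{j+1}]-\chi\omega^c(t_*)
\]
to the vorticity. This function has zero moments, is supported in $B_{4r}(Y)$, and is bounded by $MIr^{-3}$. So it is an impulse of mass at most $MIr$.

The new vorticity is $\omega_{j+1}^b+\mathcal D[m_{j+1},X_{j+1}]$, with $\omega^b_{j+1}=\omega_j^b(t_*)+(1-\chi)\omega^c(t_*)$. By Lemma \ref{lem:hop}(2), $\|\omega^b_{j+1}\|_{L^\infty}\le\|\omega^b_j\|_{L^\infty}+O(r^{10})$. There are $O(1/r)$ hops. By induction, $|m_j-m|=O(r)$ and $\|\omega_j^b\|_{L^\infty}\le\|\omega_0^b\|_{L^\infty}+1$ for all $j\le J$, so Lemma \ref{lem:hop} applies at every hop.

In one hop the polar angle of $X_j$ about the current center increases by $nr/\varrho+O(r^2)$. Hence all $X_j$ are within $O(r)$ of the arc, and $|X_J-B|=O(r)$.

\subsubsection*{Landing}
At the time $T_r$ of the last reset, add $\mu[m_J,X_J]*\zeta_h-\mathcal D[m_J,X_J]$. As for the launch, this is an impulse in a disc of radius $2h$ with mass at most $MIh$.

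\subsubsection*{Estimates}
Property (1) follows from $Jr\le\ell/n$.

Each hop lasts at most $Mnr^3/I$, which gives the bound on $T_r$. At the start of a hop, the first term of \eqref{eq:carrier} has zero mean and generates a velocity of $L^2$ norm at most $MI/r$. The second term generates a velocity of $L^2$ norm $\lesssim\|\zeta_r\|_{L^{3/2}}=o(1/r)$, and $\omega^b_j$ generates a bounded one. The energy does not increase during the hop. This proves (2).

In particular $\int_0^{T_r}\|u\|_{L^1}\,dt=O(r)$. Testing the equation for $\omega^b$ with a smooth function, and adding the $O(r^9)$ total contribution of the resets, we find that $\omega^b(t)-\omega^b_0\to0$ in distributions, uniformly on $[0,T_r]$. Since $\omega^b$ is bounded,
\begin{equation}\label{eq:frozen}
\sup_{0\le t\le T_r}\|K_\TT*(\omega^b(t)-\omega^b_0)\|_{L^\infty}=o(1).
\end{equation}
After the landing the vorticity is $\omega^b_J+\mu[m_J,X_J]*\zeta_h$. The last term converges uniformly to $\mu[m,B]*\zeta_h$. So (3) follows from \eqref{eq:frozen} and \eqref{eq:arc}.

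During the flight, $u-U=K_\TT*(\omega^c-\mu[m,A]*\zeta_h)+o(1)$ by \eqref{eq:frozen}. At a point as in (4), expand $K_\TT$ to first order about $X_j$, and discard the tail of $\omega^c$ using \eqref{eq:rough}. By Lemma \ref{lem:hop}(1), the term with $\omega^c$ is at most $C_\eta(\gamma+I)+O(r)$. The terms with $\mu*\zeta_h$, including the one after the landing, obey the same bound. Since $I\le\gamma$, this proves (4). \qed

\section{Conclusion of the proof of Proposition \ref{prop:main}}\label{sec:end}

Let $\delta'>0$ be small, depending on $\delta$ and $T$. We choose parameters in the order $\sigma,\nu,n,r,\theta$.

\subsection{Preparation}
Apply Lemma \ref{lem:space} to get $R'$. Replace $\Omega$ by its intersection with the product of $(0,T)$ and the union of the discs in that lemma. All stresses below are supported in the new $\Omega$, so the covering of the spatial projection holds for them.

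Choose a compact $\mathcal K\subset\Omega$ containing $\Supp R'$ in its interior, and let $4\eta$ be the distance from $\mathcal K$ to the complement of $\Omega$. Apply Lemma \ref{lem:ovals} to $R'$. We obtain $R^\nu$ with $O(\nu)$ arcs and $\sum I\ell\le M(\|R\|+\delta')$.

\subsection{Replacing the arcs}
We treat the times $t_j=j/\nu$ in increasing order. At $t_j$, remove the impulse $S_j*\zeta_h$ and run the relays of its arcs one after another. This is possible because Proposition \ref{prop:relay}(3) gives a vorticity bound, independent of $r$, for the next relay. The relays take place in a time window of length $O(r^2)$.

By Proposition \ref{prop:relay}(3), at the end of the window the new and the old solution differ by $o(1)$ in $L^\infty$. By Lemma \ref{lem:stab} with $p=\infty$, the same holds at all later times. Fix $r$ so small that this difference is negligible, and pass to $t_{j+1}$. Let $R''$ be the resulting stress. It consists of finitely many impulses, supported in the interior of $\mathcal K$ if $\nu$ is large.

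By Proposition \ref{prop:relay}(1), the radii of the discs add up to $O(\nu(h+1/n))=O(\nu^{-1/2}+\nu/n)$, and
\[
\|R''\|\le M\Big(\sigma h+\frac1n\Big)\sum I\ell.
\]
Both quantities are as small as we wish if $\nu$ is large and then $n$ is large.

By Proposition \ref{prop:relay}(2), the square of the $L^2_{t,x}$ norm of the solution during one relay is at most $MI\ell$, and its $L^1_tL^2$ norm is $O(r)$. The relays occupy disjoint time intervals. So for small $r$,
\[
\|u[R'']-u[R^\nu]\|_{L^2_{t,x}}\le M(\|R\|+\delta')^{1/2},\qquad\|u[R'']-u[R^\nu]\|_{L^1_tL^2}\le\delta'.
\]
Now let $(t,x)\notin\Omega$ with $t$ in the window at $t_j$. Then $x$ is at distance at least $\eta$ from the arcs of $S_j$. There are at most $16\sigma^2$ of them, each with $\gamma\lesssim1/\nu$. Proposition \ref{prop:relay}(4) bounds the change of the new solution during the window by $O(1/\nu)+o(1)$. The jump of the old solution at $x$ is $O(1/\nu)$ by \eqref{eq:arc}. Hence $|u[R'']-u[R^\nu]|\le\delta'$ outside $\Omega$, if $\nu$ is large and $r$ is small.

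\subsection{Smoothing in time}
Write $R''=\sum_iR^i\delta_{s_i}$ with distinct times $s_i$. Let $0\le g\in C_c^\infty((0,1))$ have integral $1$, and set
\[
R_1=\sum_i\theta^{-1}g\Big(\frac{t-s_i}\theta\Big)R^i(x).
\]
Then $R_1$ is smooth and $\|R_1\|\le\|R''\|$. For small $\theta$, it is supported in $\mathcal K$, and each disc of radius $r_i$ above yields one cylinder of radius $2r_i$. The time projection of $\Supp R_1$ lies in a fixed number of intervals of length $\theta$. This proves parts (1) and (2) of Proposition \ref{prop:main}.

Finally let $\theta\to0$. By Duhamel's formula, on $[s_i,s_i+\theta]$ the solution $u[R_1]$ equals
\[
u[R_1](s_i)+\Big(\int_0^{(t-s_i)/\theta}g\Big)\,\PP\D R^i+o(1)\quad\text{in }L^\infty.
\]
By Lemma \ref{lem:stab} and induction on $i$, the difference $u[R_1]-u[R'']$ is $o(1)$ off these intervals. On the $i$-th interval it is at most $|\PP\D R^i|+o(1)$ pointwise. So it tends to $0$ in $L^2_{t,x}$. The kernel of $\PP\D$ is smooth away from the origin, so outside $\Omega$ the difference is at most $C_\eta\|R''\|+o(1)$, which is at most $\delta'$.

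Adding the differences along the chain $R,R',R^\nu,R'',R_1$ gives part (3). \qed

\appendix
\section{Kernel bounds and a local antidivergence}\label{sec:app}

\subsection{The Oseen kernel}
The Euclidean bounds for the Oseen kernel \cite[Chapter 11]{LR} give, after periodization, for $0<t\le T$ and $k\ge0$,
\begin{equation}\label{eq:oseen}
|\nabla^k\mathcal O_t(x)|\lesssim(\sqrt t+|x|)^{-3-k},
\end{equation}
where $|x|$ is the distance to $0$ in $\TT^2$. Consequently
\begin{align}
\|\mathcal O_t*S\|_{L^q}&\lesssim t^{-\frac12-\frac1p+\frac1q}\|S\|_{L^p},&&1\le p\le q\le\infty,\label{eq:LpLq}\\
\|\mathcal O_t*S\|_{C^{\alpha+1/2}}&\lesssim t^{-3/4}\|S\|_{C^\alpha},&&\alpha\in\{0,\tfrac12,1,\dots\}.\label{eq:holder}
\end{align}

\subsection{A local antidivergence}
\begin{lemma}\label{lem:anti}
Let $f\in C_c^\infty(B_s(X))$ have zero moments. Then $f=\curl\D R$ for a symmetric $R\in C_c^\infty(B_s(X))$ with $\|R\|_{L^1}\le Ms^4\|f\|_{L^\infty}$.
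\end{lemma}
\begin{proof}
By scaling, take $B_s(X)=B_1$. Bogovski\u\i's operator \cite[Section III.3]{Ga} writes any $f\in C_c^\infty(B_1)$ as $(\int f)\zeta+\D F$, with $F\in C_c^\infty(B_1)$ and $\|F\|_{H^1}\le M\|f\|_{L^2}$. Applying it three times gives
\[
f=\sum_{|\alpha|\le2}c_\alpha\p^\alpha\zeta+\sum_{|\alpha|=3}\p^\alpha F_\alpha,\qquad|c_\alpha|+\|F_\alpha\|_{H^1}\le M\|f\|_{L^2}.
\]
Since the moments vanish, $c_\alpha=0$ for $|\alpha|\le1$ and $c_{(2,0)}=-c_{(0,2)}$. Every third-order derivative is a combination of first-order derivatives of $\p_1\p_2$ and $\p_1^2-\p_2^2$. Hence $f=\p_1\p_2a+(\p_1^2-\p_2^2)b$ with $a,b\in C_c^\infty(B_1)$ and $\|a\|_{L^2}+\|b\|_{L^2}\le M\|f\|_{L^2}$. Take $R_{22}=-R_{11}=a/2$ and $R_{12}=R_{21}=b$.
\end{proof}

\end{document}
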